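\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Eigenvalues of non self-adjoint Toeplitz operators with Gevrey or analytic regularity:\\ a two-term Weyl law given by optimal transport}
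\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we study the whole spectrum of non self-adjoint Toeplitz operators on the standard tori of any dimension, for symbols which do not depend on the semiclassical parameter. For almost every symbol in a Gevrey class, we obtain two terms in the asymptotics of the eigenvalue distribution. The first one is the Weyl law. The second one is the Laplacian of a Monge--Kantorovich distance between two parts of the level sets of the symbol. The regularity only fixes the size of this term, which we compute exactly, and no symbol of the class is closer to the Weyl law. For analytic symbols the term becomes macroscopic, and it gives the eigenvalue distribution to first order in the width of analyticity. The proof combines complex deformations with a lower bound on determinants by a transport cost.
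\end{abstract}

\tableofcontents

\section{Introduction}

A basic aim of semiclassical analysis is to read the spectrum of an operator from its symbol. For a Toeplitz operator $T_N(f)$ with real symbol, the first answer is the Weyl law: the eigenvalues are distributed according to the image of the Liouville measure by $f$. When $f$ is complex valued, there are quasimodes at every point where the Poisson bracket of $\re f$ and $\im f$ has the right sign \cite{BU,DSZ}. They need not be close to eigenfunctions, and the Weyl law can fail completely.

Two opposite behaviours are known. If $f$ is analytic and the phase space is a surface, the eigenvalues near some special energies lie along curves and satisfy Bohr--Sommerfeld conditions. This is proved by Reguer \cite{Reg} near elliptic critical values, and by Deleporte and Le Floch \cite{DLF} near regular values of almost real symbols; see \cite{HZ} for pseudodifferential operators. On the other hand, adding a small random matrix to $T_N(f)$ restores the Weyl law \cite{CZ,Vog20,Olt}. As observed in \cite{Reg}, the precise spectral results all seem to require analyticity. This leads to a global question: for one fixed symbol, what does the regularity do to the spectrum, and by which mechanism does the Weyl law break down?

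We answer this question on $M=\Rm^{2n}/\Zm^{2n}$, $n\ge1$, with its standard Kähler structure, Lebesgue measure and Euclidean distance. The operator $T_N(f)$ acts on a space of dimension $N^n$. We compare the logarithmic potentials of its eigenvalues and of the Weyl measure,
\[
\Uc_{N,f}(z)=\frac1{N^n}\log|\det(T_N(f)-z)|,\qquad \Uc_f(z)=\int_M\log|f(x)-z|\,dx .
\]
Let $J(x',x'')=(x'',-x')$ and $\{f,g\}=\nabla f\cdot J\nabla g$. We define the \emph{transport length} of a smooth symbol $f$ by
\begin{equation}\label{eq_L}
\Lc_f(z)=\sup_{G\in C^\infty(M,\Rm),\ |\nabla G|\le1}\int_M\nabla G\cdot V_z\,dx,\qquad V_z=\frac1{2\pi}J\im\frac{\nabla f}{f-z}.
\end{equation}
If $z$ is a regular value, the signed measure $\nu_z=\{\re f,\im f\}\,\delta(f-z)$ on $f^{-1}(z)$ has total mass zero. Then $\Lc_f(z)$ is the least cost of transporting its positive part onto its negative part, the cost being the distance (Lemma \ref{le_L}). For $n=1$, it is the minimal total length of segments joining the preimages of $z$ with positive orientation to those with negative orientation. This is the minimal connection of \cite{BCL}.

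Let $e_k(x)=e^{2\pi ik\cdot x}$, $0<s\le1$ and $\rho>0$. We denote by $G^s_\rho$ the space of functions $f=\sum\hat f(k)e_k$ such that $\sum|\hat f(k)|e^{\rho'|k|^s}<\infty$ for all $\rho'<\rho$. It is a Gevrey class of order $1/s$, and an analytic class for $s=1$. Given $f_0$ and $a>0$, we consider the symbols
\begin{equation}\label{eq_random}
f=f_0+a\sum_{k\in\Zm^{2n}}\omega_k\,e^{-\rho|k|^s}e_k,
\end{equation}
where the $\omega_k$ are independent standard complex Gaussian variables. They are drawn once and do not depend on $N$. If $f_0\in G^s_\rho$, then $f\in G^s_\rho$ almost surely. Finally, we write
\begin{equation}\label{eq_eta}
c(t)=\rho t^s+\frac{\pi t^2}{2N},\qquad \eta_N=\inf_{t>0}\frac{c(t)}t .
\end{equation}
Thus $\eta_N=\rho$ if $s=1$, and otherwise
\[
\eta_N=(2-s)\,\rho^{\frac1{2-s}}\Big(\frac{\pi}{2(1-s)N}\Big)^{\frac{1-s}{2-s}} .
\]

\begin{theorem}\label{th_gevrey}
Let $0<s<1$ and $\rho>0$, and let $D\subset\Cm$ be a disc.
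\begin{enumerate}
\item For every $f\in G^s_\rho$, we have $\int_D(\Uc_{N,f}-\Uc_f+\eta_N\Lc_f)_+\,dz=o(\eta_N)$.
\item For every $f_0\in G^s_\rho$ and $a>0$, the symbol \eqref{eq_random} almost surely satisfies
\[
\|\Uc_{N,f}-\Uc_f+\eta_N\Lc_f\|_{L^1(D)}=o(\eta_N).
\]
In particular, almost surely, the eigenvalues $\lambda_j$ of $T_N(f)$ satisfy, for all $\chi\in C^\infty(\Cm)$,
\begin{equation}\label{eq_weyl2}
\frac1{N^n}\sum_j\chi(\lambda_j)=\int_M\chi(f)\,dx-\frac{\eta_N}{2\pi}\int_\Cm\Lc_f\,\Delta\chi\,dz+o(\eta_N).
\end{equation}
\end{enumerate}
\end{theorem}

There is no assumption on the critical points of $f_0$, nor on the size of its imaginary part. The second term vanishes only if $\{\re f,\im f\}\equiv0$. Its shape is the same in all the classes, and its size becomes of order one when the symbol is analytic.

\begin{theorem}\label{th_analytic}
Let $s=1$, let $f_0$ be real-analytic and let $D$ be a disc.
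\begin{enumerate}
\item For all $\rho,a>0$, almost surely, every limit point $\Uc$ of $(\Uc_{N,f})_N$ in $L^1(D)$ satisfies $\Uc_f-\rho\Lc_f\le\Uc\le\Uc_f$ almost everywhere.
\item Let $\rho_j\to0$ and $0<a_j\le\rho_j^{2n+5}$, and let $f_j$ be the corresponding symbols \eqref{eq_random}. Almost surely, as $j\to\infty$,
\[
\limsup_{N\to\infty}\|\Uc_{N,f_j}-\Uc_{f_0}+\rho_j\Lc_{f_0}\|_{L^1(D)}=o(\rho_j).
\]
\end{enumerate}
\end{theorem}

At the other end of the scale, the exponent of $\eta_N$ tends to $-\frac12$ as $s\to0$. No smooth symbol with non-zero bracket does better.

\begin{theorem}\label{th_smooth}
Let $f\in C^\infty(M)$ with $\{\re f,\im f\}\not\equiv0$, and let $D\supset f(M)$ be a disc. Then $(N/\log N)^{1/2}\,\|\Uc_{N,f}-\Uc_f\|_{L^1(D)}\to\infty$.
\end{theorem}

Let us compare these statements with earlier work. Melin and Sjöstrand \cite{MS02} bound the determinant of an analytic operator from above by deforming the phase space, and they identify the first variation of their bound with the measure $\nu_z$. Our upper bounds follow their idea. Their exact results \cite{MS03} concern two degrees of freedom and almost commuting real and imaginary parts. Probabilistic Weyl laws go back to Hager and Sjöstrand \cite{Hag,HS}. For Toeplitz operators and quantised tori they are proved in \cite{CZ,Vog20,Olt}, and more recently with random potentials in \cite{Ber}. In these works the perturbation depends on the semiclassical parameter, and one obtains the first term with a bound on the remainder. Fixed random coefficients of lower order are considered at high energy in \cite{BMS}. The closest finer result that we know is due to Vogel \cite{Vog17}, who computes the effect of tunnelling on the average density of eigenvalues in a one-dimensional model. The exponent $\frac1{2-s}$ of $N\eta_N$ also appears in the decay of Bergman kernels for Gevrey potentials \cite{HX}. To our knowledge, neither a second term such as \eqref{eq_weyl2} nor the role of optimal transport has appeared before.

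The following picture explains the formula. The mode $e_k$ of the symbol moves a state by a distance $|k|/N$, with amplitude $e^{-c(|k|)}$. The cheapest way to cross a distance $\ell$ is by a chain of such jumps, and it has amplitude $e^{-N\eta_N\ell}$. The operator $T_N(f)-z$ and its adjoint have about $N^{n-1}$ quasimodes each, distributed according to the two parts of $\nu_z$. The determinant is dominated by the best way of joining the first family to the second one.

The difficulty is to exclude cancellations. We do so in Proposition \ref{prop_det}, which bounds a determinant from below by a transport cost. It relies on a variant of an inequality of Anari and Oveis Gharan \cite{AOG}, in the line of Gurvits \cite{Gur}. It uses perturbations of rank one, which are not Toeplitz operators with symbols of acceptable size. We therefore apply it in a much larger class of perturbations, and come back to $G^s_\rho$ by convexity.

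The article is organised as follows. Section \ref{sec_tools} gathers the tools on coherent states and on $\Lc_f$. Section \ref{sec_upper} proves the upper bounds. Section \ref{sec_lower} shows that, near any smooth symbol, some perturbation has a large determinant. In Section \ref{sec_random}, we pass to almost every perturbation, prove the theorems and describe the spectrum on an example. Two inequalities on polynomials are proved in Appendix \ref{sec_app}.

\subsection*{Notations}

We write $h=1/N$, $d=N^n$ and $t_+=\max(t,0)$, and $N$ is always large. The lattice $\Lambda=(h\Zm/\Zm)^{2n}\subset M$ has $d^2$ points. For a function $\varphi$ on $\Lambda$, $\av\varphi$ is its mean value. Its discrete gradient $\nabla_h\varphi(x)$ has components $N(\varphi(x+hv)-\varphi(x))$, where $v$ runs over the coordinate vectors. We write $Q_N=\Zm^{2n}\cap\,]-\frac N2,\frac N2]^{2n}$, and $dz$ for the area measure. The constants $C$ do not depend on $N$, on $x$, or on $z\in D$.

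\section{Semiclassical tools}\label{sec_tools}

\subsection{Coherent states and determinants}

For $k=(k',k'')\in\Zm^{2n}$, let $\mathbf k=k'+ik''$. On entire functions of $w=x'+ix''$, we set
\[
W_kF(w)=e^{i\pi\overline{\mathbf k}\cdot w-\pi h|k|^2/2}F(w+ih\mathbf k).
\]
The quantum space $\mathcal H_N$ consists of the entire functions fixed by $W_{Nv}$ for every coordinate vector $v$. It has the norm $(\int_M|F|^2e^{-\pi N|w|^2}dx)^{1/2}$ and dimension $d$. The operator $T_N(f)$ is the multiplication by $f$ followed by the orthogonal projection on $\mathcal H_N$, so $\|T_N(f)\|\le\|f\|_\infty$. We recall the following classical facts, see for instance \cite{BDB}. The $W_k$ are unitary on $\mathcal H_N$, and
\begin{equation}\label{eq_weyl}
W_kW_l=e^{i\pi hk\cdot Jl}W_{k+l},\qquad T_N(e_k)=e^{-\pi h|k|^2/2}W_k .
\end{equation}
Moreover $W_{k+Nl}=\pm W_k$, the trace of $W_k$ vanishes unless $k\in N\Zm^{2n}$, and $(W_k)_{k\in Q_N}$ is a basis of $\mathrm{End}(\mathcal H_N)$. Expanding in Fourier series, \eqref{eq_weyl} gives, for smooth $f$ and $g$,
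\begin{equation}\label{eq_product}
\|T_N(f)T_N(g)-T_N(fg)\|\le Ch .
\end{equation}

Using the reproducing kernel, we write $T_N(f)=d\int_Mf(x)\Pi_x\,dx$, where $\Pi_x\ge0$ has rank one. By \eqref{eq_weyl},
\begin{equation}\label{eq_Pi}
\Pi_x=\frac1d\sum_{k\in\Zm^{2n}}e^{-\pi h|k|^2/2}\,\overline{e_k(x)}\,W_k,\qquad W_k\Pi_xW_k^{-1}=\Pi_{x+hJk},
\end{equation}
and $\tr\Pi_x=1+O(e^{-N/C})$. For $x\in\Lambda$, let $u_x$ be a unit vector in the range of $\Pi_x$.

\begin{lemma}\label{le_coh}
\begin{enumerate}
\item $W_ku_x$ is proportional to $u_{x+hJk}$, and $d\av{u_xu_x^*}=\mathrm{Id}$.
\item $u_x^*W_ku_x=e_k(x)+O(h|k|^2)$ and $\|W_ku_x-e_k(x)u_x\|\le C\sqrt h\,|k|$.
\item For $x,y\in\Lambda$, there is $l\in\Zm^{2n}$ with $|l|=N\dist(x,y)$ such that $u_xu_y^*=\sum_ka_kW_{l+k}$, where $|a_k|\le Cd^{-1}e^{-\pi h|k|^2/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq_Pi}. The operator $d\av{u_xu_x^*}$ then commutes with all the $W_k$, so it is scalar, and its trace is $d$. If $|k|\le N/4$, \eqref{eq_Pi} gives $\tr(W_k\Pi_x)=e^{-\pi h|k|^2/2}e_k(x)+O(e^{-N/C})$. This proves the first estimate of item 2, which is trivial for $k=0$ and for $|k|>N/4$. The second estimate follows by expanding the square of the norm. For item 3, choose $l$ of minimal length with $x=y+hJl$, and multiply the expansion of $\Pi_y$ by $W_l$.
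\end{proof}

In particular, with constants controlled by $\sum(1+|k|)^2|\hat f(k)|$,
\begin{equation}\label{eq_coh}
u_x^*T_N(f)u_x=f(x)+O(h),\qquad\|T_N(f)u_x-f(x)u_x\|\le C\sqrt h .
\end{equation}

\begin{lemma}\label{le_det}
\begin{enumerate}
\item Let $h\le\sigma\le1$ and $\|g\|_{C^1}\le B$. Assume that an operator $A$ satisfies $|u_x^*Au_x-g(x)|\le B\sigma$ and $\|Au_x-g(x)u_x\|^2\le B\sigma$ on $\Lambda$. Then, for $z\in D$ and with $C=C(B,D)$,
\[
\frac1d\log|\det(A-z)|\le\frac12\int_M\log(|g-z|^2+C\sigma)\,dx .
\]
\item Let $f$ be smooth, $P=T_N(f)-z$, $\eps\le1$ and $\eps^2/h\to\infty$. Then
\[
\frac1{2d}\log\det(P^*P+\eps^2)\ge\Uc_f(z)-Ch .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a positive operator $S$, Lemma \ref{le_coh} and Jensen's inequality give
\[
\frac1d\log\det S=\av{u_x^*(\log S)u_x}\le\av{\log u_x^*Su_x}.
\]
We take $S=(A-z)^*(A-z)$, assuming that it is invertible. Expanding the square, $\|(A-z)u_x\|^2\le|g(x)-z|^2+C\sigma$. Since $|g-z|^2$ varies by $O(h)$ on each cell of $\Lambda$, item 1 follows.

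By \eqref{eq_product}, $P^*P+\eps^2\ge T_N(F)$ with $F=|f-z|^2+\eps^2/2$. For a unit eigenvector $v$ of $T_N(F)$, the eigenvalue is the mean of $F$ for the probability measure $d\,(v^*\Pi_xv)\,dx$. Applying Jensen's inequality and summing over an orthonormal eigenbasis, we get $\frac1d\log\det T_N(F)\ge\int\log F\,\tr\Pi_x\,dx\ge2\Uc_f(z)-Ch$.
\end{proof}

\subsection{The transport length}

All our remainders will be estimated by integrating in $z$ first, with $x$ fixed. For $w,w'$ in a bounded set and $\sigma,|b|$ small, polar coordinates give
\begin{equation}\label{eq_int}
\begin{gathered}
\int_D\log\Big(1+\frac\sigma{|w-z|^2}\Big)dz\le C\sigma|\log\sigma|,\qquad\int_D\frac{dz}{(|w-z|+\sigma)^2}\le C|\log\sigma|,\\
\int_D\Big|\log\Big|1+\frac b{w-z}\Big|-\re\frac b{w-z}\Big|dz\le C|b|^2\log\frac1{|b|},\\
\int_D\big|\log|w-z|-\log|w'-z|\big|\,dz\le C|w-w'| .
\end{gathered}
\end{equation}
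For $\delta>0$, we introduce the smooth field
\[
V_{z,\delta}=\frac1{2\pi}J\im\frac{\overline{(f-z)}\,\nabla f}{|f-z|^2+\delta^2}.
\]
For every $x$, we have
\begin{equation}\label{eq_V}
\int_D|V_z(x)|\,dz\le C,\qquad\int_D|V_z(x)-V_{z,\delta}(x)|\,dz\le C\delta .
\end{equation}

\begin{lemma}\label{le_L}
The map $f\mapsto\Lc_f$ is continuous from the $C^1$ topology to $L^1(D)$. If $z$ is a regular value of $f$, then $\Lc_f(z)$ is the Monge--Kantorovich distance between the positive and negative parts of $\nu_z$. In particular $\Lc_f=0$ outside $f(M)$, and $\Lc_f=0$ almost everywhere if and only if $\{\re f,\im f\}\equiv0$.
\end{lemma}

\begin{proof}
Translations are continuous on $L^1_{loc}$, so $f\mapsto V$ is continuous from $C^1$ to $L^1(M\times D)$. This gives the first claim. A direct computation shows that
\[
\operatorname{div}V_{z,\delta}=\frac{\delta^2}{\pi(|f-z|^2+\delta^2)^2}\{\re f,\im f\}.
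\]
At a regular value, $\delta\to0$ gives $\operatorname{div}V_z=\nu_z$, and we apply the Kantorovich--Rubinstein duality \cite{Vil}. If the bracket does not vanish at a point, $f$ is a submersion there. By Sard's theorem, $\nu_z\ne0$ for a set of regular values of positive measure. If the bracket vanishes identically, then $\nu_z=0$ at every regular value.
\end{proof}

\section{Complex deformations}\label{sec_upper}

In this section the symbols are deterministic. We write
\[
\|f\|_{N,\eta}=\sum_k(1+|k|)^3|\hat f(k)|\exp\Big[\Big(\eta|k|-\frac{\pi|k|^2}{2N}\Big)_+\Big].
\]

\begin{proposition}\label{prop_upper}
Let $G$ be a real trigonometric polynomial with $|\nabla G|\le1$. There is $C_G\ge2$ with the following property. If $0<\eta\le1/C_G$ and $\|f\|_{N,\eta(1+C_G\eta)}\le B$, then, with $\sigma=h+\eta^2$,
\[
\int_D\Big(\Uc_{N,f}(z)-\Uc_f(z)-\eta\int_M\nabla G\cdot V_z\,dx\Big)_+dz\le C(G,B,D)\,\sigma|\log\sigma| .
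\]
\end{proposition}

\begin{proof}
Let $H=T_N(G)$, and write $S(t)=e^{tH}Se^{-tH}$ for any operator $S$. The constant $C_G$ may increase from line to line. By \eqref{eq_Pi}, $[H,W_k]=W_k\Delta_k$ with $\Delta_k=T_N(G(\cdot+hJk)-G)$. Hence
\begin{equation}\label{eq_ode}
\partial_tW_k(t)=W_k(t)\Delta_k(t).
\end{equation}
We have $\|\Delta_k\|\le h|k|$. Also, $\Delta_k$ is a combination of the $W_l$, where $l$ is one of the finitely many frequencies of $G$, and the moduli of the coefficients have sum at most $C_Gh|k|$.

We first apply \eqref{eq_ode} to these frequencies. The maximum $m(t)$ of the norms $\|W_l(t)\|$ satisfies $m(t)\le1+C_Gh\int_0^tm^2$. So $m(t)\le2$ and $\|W_l(t)-W_l\|\le C_Ght$ for $0\le ht\le1/C_G$. It follows that $\|\Delta_k(t)-\Delta_k\|\le C_Gh^2t|k|$ for all $k$. By Gronwall's lemma, for $0\le t\le N\eta$,
\[
\|W_k(t)\|\le e^{\eta(1+C_G\eta)|k|}.
\]
Integrating \eqref{eq_ode} again,
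\[
\|W_k(N\eta)-W_k-N\eta W_k\Delta_k\|\le C_G\eta^2(1+|k|)^2e^{\eta(1+C_G\eta)|k|}.
\]
Moreover $N\Delta_k=T_N(Jk\cdot\nabla G)+O(h|k|^2)$, so Lemma \ref{le_coh} and \eqref{eq_coh} give
\[
NW_k\Delta_ku_x=e_k(x)\,Jk\cdot\nabla G(x)\,u_x+O\big(\sqrt h(1+|k|)^2\big).
\]
We multiply by $\hat f(k)e^{-\pi h|k|^2/2}$ and sum over $k$. For $A=e^{N\eta H}T_N(f)e^{-N\eta H}$, we obtain
\[
Au_x=T_N(f)u_x+(g-f)(x)u_x+O(\eta\sqrt h+\eta^2),\qquad g=f+\frac\eta{2\pi i}J\nabla f\cdot\nabla G .
\]
Hence Lemma \ref{le_det} applies to $A$ and $g$, and $\det(A-z)=\det(T_N(f)-z)$. By \eqref{eq_int}, its right-hand side is
\[
\Uc_f(z)+\int_M\re\frac{g-f}{f-z}\,dx=\Uc_f(z)+\eta\int_M\nabla G\cdot V_z\,dx
\]
up to $O(\sigma|\log\sigma|)$ in $L^1(D)$.
\end{proof}

\begin{corollary}\label{cor_upper}
Let $f_j\to f$ in $C^1$, $N_j\to\infty$ and $\eta_j\to0$, with $N_j^{-1}\log N_j=o(\eta_j)$. If $\|f_j\|_{N_j,(1+\theta)\eta_j}$ is bounded for some $\theta>0$, then
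\[
\int_D(\Uc_{N_j,f_j}-\Uc_{f_j}+\eta_j\Lc_f)_+\,dz=o(\eta_j).
\]
\end{corollary}

\begin{proof}
For almost every $z$, $V_z\in L^1(M)$. Using Fejér sums, the supremum \eqref{eq_L} can be restricted to a countable family of trigonometric polynomials $G_i$. By monotone convergence, finitely many of them give $\Lc_f$ up to an arbitrarily small error in $L^1(D)$. We apply Proposition \ref{prop_upper} to each of these $-G_i$. Its remainder is $o(\eta_j)$, and the fields $V$ associated with $f_j$ converge in $L^1(M\times D)$ to that of $f$.
\end{proof}

\section{Lower bound on the determinant}\label{sec_lower}

We work in this section under the following hypothesis.

\begin{hypothesis}\label{hyp}~
\begin{itemize}
\item $f\in C^\infty(M)$, $0<s\le1$, $\rho>0$, and $\eta=\eta_N$ is given by \eqref{eq_eta}.
\item If $s<1$, $Nr$ is the point where $c(t)/t$ is minimal. If $s=1$, $r=N^{-1/4}$.
\item $\eps^2=(h/r+\sqrt h\,r)\log N$ and $\tau_0=N^{-s/2}$.
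\item For $z\in D$, we write $P=T_N(f)-z$, $p=f-z$ and $p_\eps=|p|+\eps$.
\end{itemize}
\end{hypothesis}

The number $r$ is the length of the optimal jumps. If $s<1$, both $r$ and $\eta$ are constant multiples of $N^{-(1-s)/(2-s)}$, and
\[
\eps^2/\eta\le C\big(N^{-s/(2-s)}+N^{-1/2}\big)\log N .
\]
In all cases $r\log N\to0$, $Nr\to\infty$, $\eps\to0$ and $\eps^2/h\to\infty$. Furthermore
\begin{equation}\label{eq_par}
c(Nr)=(1+o(1))N\eta r,\qquad\frac h{r\eps^2}+\frac{hr^2}{\eps^4}+\frac{hr}{\eps^3}\to0,\qquad\eps^2\log^2N=o(\tau_0\eta).
\end{equation}

\subsection{Determinants and transport plans}

We define two functions on $\Lambda$,
\[
\alpha(x)=\eps^2u_x^*(PP^*+\eps^2)^{-1}u_x,\qquad\beta(x)=\eps^2u_x^*(P^*P+\eps^2)^{-1}u_x .
\]
They take values in $[h/C,1]$, and $\av\alpha=\av\beta$ because $PP^*$ and $P^*P$ have the same spectrum. A \emph{plan} is a function $\gamma\ge0$ on $\Lambda^2$ with $\sum_y\gamma(x,y)=\alpha(x)$ and $\sum_x\gamma(x,y)=\beta(y)$.

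\begin{proposition}\label{prop_det}
For every plan $\gamma$ and every function $\ell:\Lambda^2\to\Rm$, there are complex numbers $t_{xy}$ of modulus $1$ such that
\begin{multline*}
\frac1d\log\Big|\det\Big(P+\frac1d\sum_{x,y}t_{xy}e^{-\ell(x,y)}u_xu_y^*\Big)\Big|\\
\ge\frac1{2d}\log\det(P^*P+\eps^2)-\frac1{d^2}\sum_{x,y}\gamma(x,y)\ell(x,y)-C\av\alpha\log N .
\end{multline*}
\end{proposition}

\begin{proof}
For $j=(x,y)$, let $v_j=d^{-1/2}e^{-\ell(j)}u_x$ and $v'_j=d^{-1/2}u_y$. Consider
\[
F(\xi,\zeta)=\det\begin{pmatrix}X&P\\-P^*&Z\end{pmatrix},\qquad X=\sum_j\xi_jv_jv_j^*,\quad Z=\sum_j\zeta_jv'_jv_j'^*.
\]
If $P$ is invertible, let $R$ be the matrix with entries $R_{ij}=v_i'^*P^{-1}v_j$, and let $R_{T,S}$ be its minors. By the Cauchy--Binet formula,
\begin{gather*}
F=|\det P|^2\det\big(1+P^{-1}X(P^*)^{-1}Z\big)=|\det P|^2\sum_{|S|=|T|}|R_{T,S}|^2\,\xi^S\zeta^T,\\
\det\Big(P+\sum t_jv_jv_j'^*\Big)=\det P\sum_SR_{S,S}\,t^S .
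\end{gather*}
By continuity, for every $P$, the polynomial $F$ has degree at most one in each variable and non-negative coefficients $F_{S,T}$. Moreover $\sum_SF_{S,S}$ is the mean of $|\det(P+\sum t_jv_jv_j'^*)|^2$ over the torus $|t_j|=1$.

Next, $F\neq0$ when $\im\xi_j>0>\im\zeta_j$ for all $j$. Indeed, if $Xa+Pb=0$ and $P^*a=Zb$, then $a^*Xa=-\overline{b^*Zb}$. So $\im a^*Xa=\im b^*Zb$. The left side is non-negative and the right side is non-positive, so both vanish. The $u_x$ span $\mathcal H_N$, hence $a=b=0$. Lemma \ref{le_cap} with $\theta_j=\gamma(j)/d$ now gives
\begin{equation}\label{eq_cap}
\log\sum_SF_{S,S}\ge\inf_{\xi,\zeta>0}\Big(\log F-\sum_j\theta_j\log(\xi_j\zeta_j)\Big)-\sum_j\mathsf H(\theta_j).
\end{equation}

The polynomial $F$ only depends on $\tilde\xi(x)=\sum_y\xi_{(x,y)}e^{-2\ell(x,y)}$ and $\tilde\zeta(y)=\sum_x\zeta_{(x,y)}$. It has non-negative coefficients in these variables too, by the same computation. So $\log F$ is a convex function of $(\log\tilde\xi,\log\tilde\zeta)$. When $\tilde\xi=\tilde\zeta=\eps$, we have $X=Z=\eps$ and $F=\det(P^*P+\eps^2)$. The diagonal blocks of the inverse matrix are then $\eps(PP^*+\eps^2)^{-1}$ and $\eps(P^*P+\eps^2)^{-1}$, so the gradient of the convex function is $(\alpha/d,\beta/d)$. Since $\eps\le1$,
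\begin{align*}
\log F-\log\det(P^*P+\eps^2)&\ge\frac1d\sum_x\alpha(x)\log\tilde\xi(x)+\frac1d\sum_y\beta(y)\log\tilde\zeta(y)\\
&\ge\sum_j\theta_j\big(\log(\xi_j\zeta_j)-2\ell(j)\big).
\end{align*}
In the last step we used that $\gamma$ is a plan, and that each sum $\tilde\xi$, $\tilde\zeta$ is larger than its terms. Finally $\mathsf H(\theta)\le\theta\log(e/\theta)$, and there are $d^4$ indices with $\sum\theta_j=d\av\alpha$. By concavity, $\sum\mathsf H(\theta_j)\le Cd\av\alpha\log N$. We insert these bounds in \eqref{eq_cap} and divide by $2d$.
\end{proof}

\subsection{The transport cost}

We now estimate
\[
\Tc_z=\min_\gamma\frac1{d^2}\sum_{x,y}\gamma(x,y)\,c(N\dist(x,y)).
\]
The first step is to write $\beta-\alpha$ as an exact discrete divergence.

\begin{lemma}\label{le_current}
On $\Lambda$, we have
\begin{equation}\label{eq_ab}
\frac{\eps^2}{Cp_\eps^2}\le\beta\le\frac{C\eps^2}{p_\eps^2},\qquad|\alpha-\beta|\le\frac{Ch}{p_\eps^2}.
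\end{equation}
There is a field $Y:\Lambda\to\Rm^{2n}$ with $|Y|\le C/p_\eps$ such that, for all $\varphi:\Lambda\to\Rm$,
\begin{equation}\label{eq_div}
\av{\varphi(\beta-\alpha)}=h\av{\nabla_h\varphi\cdot Y}.
\end{equation}
For each $\delta>0$, $Y(x)-V_z(x)\to0$ uniformly on the set where $|f(x)-z|\ge\delta$.
\end{lemma}

\begin{proof}
Let $S=(P^*P+\eps^2)^{-1/2}$. We have $\|S\|\le1/\eps$ and $\|SP^*\|\le1$, and $P^*u_x=\overline{p(x)}u_x+O(\sqrt h)$ by \eqref{eq_coh}. As $\sqrt h\le\eps$, it follows that $\|Su_x\|\le C/p_\eps(x)$. The same holds for $S'=(PP^*+\eps^2)^{-1/2}$. This gives the upper bound on $\beta$. The lower bound follows from $1\le\|Su_x\|\,\|S^{-1}u_x\|$. We also have $\alpha-\beta=\eps^2u_x^*S'^2[P^*,P]S^2u_x$, and $\|[P^*,P]\|\le Ch$ by \eqref{eq_product}. This completes the proof of \eqref{eq_ab}.

Let $Q=S^2P^*=P^*S'^2$ and $q_k(x)=u_x^*QW_ku_x$. Since $QQ^*\le S^2$, we have $|q_k(x)|\le\|Q^*u_x\|\le C/p_\eps(x)$. By Lemma \ref{le_coh}, $u_x^*W_kQu_x=q_k(x-hJk)$. Writing $b_k=\hat f(k)e^{-\pi h|k|^2/2}$, we get
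\[
\beta(x)-\alpha(x)=u_x^*(PQ-QP)u_x=\sum_kb_k\big(q_k(x-hJk)-q_k(x)\big).
\]
Along a monotone lattice path from $x$ to $x+hJk$,
\[
\varphi(x+hJk)-\varphi(x)=h\sum_iv_{k,i}\cdot\nabla_h\varphi(x+y_{k,i}).
\]
Here there are at most $C|k|$ terms, the $v_{k,i}$ are signed coordinate vectors with sum $Jk$, and $|y_{k,i}|\le h|k|$. So \eqref{eq_div} holds with
\[
Y(x)=\re\sum_k\sum_ib_k\,q_k(x-y_{k,i})\,v_{k,i}.
\]
The bound on $Y$ follows from $p_\eps(x)\le C(1+|k|)\,p_\eps(x-y_{k,i})$ and the decay of $\hat f$.

Finally, $1-\beta(x)=u_x^*QPu_x=p(x)q_0(x)+O(\sqrt h/p_\eps)$ and $q_k=e_kq_0+O(\sqrt h|k|/p_\eps)$. So for fixed $k$, $q_k-e_k/p\to0$ uniformly where $|p|\ge\delta/2$. By dominated convergence in $k$, on $\{|p|\ge\delta\}$ the field $Y$ is uniformly close to
\[
\re\sum_k\frac{\hat f(k)e_k\,Jk}{p}=\re\frac{J\nabla f}{2\pi i\,p}=V_z. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop_cost}
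We have $\int_D(\Tc_z/\eta-\Lc_f(z))_+\,dz\to0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Write $\kappa=N\eta$. By linear programming duality, $\Tc_z=\av{\varphi_1\alpha}-\av{\varphi_2\beta}$ for some functions with $\varphi_1(x)-\varphi_2(y)\le c(N\dist(x,y))$. Let $g=\varphi_2-\varphi_1$. Then $g\ge0$ and
\begin{equation}\label{eq_dual}
\Tc_z=\av{\varphi_1(\alpha-\beta)}-\av{g\beta},\qquad\varphi_1(x)-\varphi_1(y)\le c(N\dist(x,y))+g(y).
\end{equation}
The function $\varphi_1$ is thus $\kappa$-Lipschitz at scale $r$, up to a defect $g$. We will absorb this defect in the term $-\av{g\beta}$.

\emph{Step 1: the defect.} Let $\bar g(x)$ be the mean of $g$ over the lattice ball of centre $x$ and radius $2r$. If $\dist(x,y)\le2r$, then $p_\eps(y)\le p_\eps(x)+Cr$. Hence
\[
\frac{p_\eps(y)^2}{p_\eps(x)^2}\le C\Big(1+\frac{r^2}{\eps^2}\Big),\qquad\frac{p_\eps(y)^2}{p_\eps(x)}\le C\Big(1+\frac{r^2}\eps\Big).
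\]
Using the lower bound on $\beta$ in \eqref{eq_ab}, and then \eqref{eq_par}, we obtain
\begin{equation}\label{eq_defect}
h\av{\frac{g+\bar g}{p_\eps^2}}+\frac hr\av{\frac{\bar g}{p_\eps}}+\frac hr\av g\le o(1)\av{g\beta},
\end{equation}
uniformly in $z\in D$.

\emph{Step 2: smoothing at scale $r$.} Let $\varphi$ be the convolution of $\varphi_1$ with a probability vector on $\Lambda$, supported in the ball of radius $r$. We choose this vector of size $O((Nr)^{-2n})$, with discrete gradient $O(r^{-1}(Nr)^{-2n})$. By \eqref{eq_par}, $c(3Nr)\le C\kappa r$. So \eqref{eq_dual} gives $|\varphi_1(y)-\varphi(x)|\le C\kappa r+g(y)+C\bar g(x)$ for $\dist(x,y)\le2r$. Therefore
\begin{equation}\label{eq_moll}
|\varphi_1-\varphi|\le C(\kappa r+g+\bar g),\qquad|\nabla_h\varphi|\le C(\kappa+\bar g/r).
\end{equation}
With \eqref{eq_ab} and \eqref{eq_defect}, this gives
\begin{equation}\label{eq_s2}
|\av{(\varphi_1-\varphi)(\alpha-\beta)}|\le C\eta r\av{p_\eps^{-2}}+o(1)\av{g\beta}.
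\end{equation}

\emph{Step 3: smoothing at a fixed scale.} Fix $\delta>0$. From now on the terms $o(1)$ may depend on $\delta$, but $C$ does not. Choose an even trigonometric polynomial $\psi\ge0$ of integral $1$ such that $\tilde V=\psi*V_{z,\delta}$ satisfies $|\tilde V-V_{z,\delta}|\le\delta$ for all $z\in D$. For large $N$, $\av\psi=1$. We have $|Y-\tilde V|\le C_\delta/p_\eps$, so \eqref{eq_moll} and \eqref{eq_defect} give
\begin{equation}\label{eq_s3}
h\big|\big\langle\nabla_h\varphi\cdot(Y-\tilde V)\big\rangle\big|\le C\eta\big\langle|Y-\tilde V|\big\rangle+o(1)\av{g\beta}.
\end{equation}

Let $G(x)=\av{\psi(x-\cdot)\varphi}$ for $x\in M$. It is a trigonometric polynomial of fixed degree, so $\|\nabla^2G\|_\infty\le C_\delta\|\nabla G\|_\infty$. For $x\in\Lambda$ and a lattice vector $v$ with $|v|\le r$, averaging \eqref{eq_dual} gives
\[
G(x+v)-G(x)\le c(Nr)+C_\delta\av g.
\]
We take $x$ within $O(h)$ of a point where $|\nabla G|$ is maximal, and $v$ within $O(h)$ of the vector of length $r$ in the direction of this gradient. By Taylor's formula, the left side is $(1+o(1))\,r\|\nabla G\|_\infty$. Hence
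\[
\|\nabla G\|_\infty\le(1+o(1))\kappa+C_\delta\av g/r .
\]
Let $\Lc^\delta(z)\le C_\delta$ be the supremum \eqref{eq_L} with $V_{z,\delta}$ in place of $V_z$. Since $\langle\nabla_h\varphi\cdot\tilde V\rangle=\int_M\nabla_hG\cdot V_{z,\delta}\,dx$, we get
\begin{equation}\label{eq_s4}
h\big|\big\langle\nabla_h\varphi\cdot\tilde V\big\rangle\big|\le h\|\nabla G\|_\infty(\Lc^\delta(z)+C_\delta h)\le\eta(\Lc^\delta(z)+o(1))+o(1)\av{g\beta}.
\end{equation}

\emph{Step 4: conclusion.} We add \eqref{eq_s2}, \eqref{eq_s3} and \eqref{eq_s4}, and use \eqref{eq_div} and \eqref{eq_dual}. For large $N$ the terms $o(1)\av{g\beta}$ are absorbed, and
\[
\Tc_z/\eta\le\Lc^\delta(z)+C\av{|Y-V_{z,\delta}|}+Cr\av{p_\eps^{-2}}+C\delta+o(1).
\]
We integrate over $D$. By \eqref{eq_V}, $\|\Lc^\delta-\Lc_f\|_{L^1(D)}\le C\delta$. By \eqref{eq_int}, the third term contributes $O(r\log N)$. For the second term, fix $x$. The region $|p|\le\delta$ contributes $O(\delta)$, since both fields are $O(1/|p|)$. The region $|p|\ge\delta$ contributes $O(\delta)+o(1)$, by Lemma \ref{le_current} and \eqref{eq_V}. So the upper limit of the integral in the statement is at most $C\delta$, for every $\delta>0$.
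\end{proof}

\subsection{Interpolation between classes of perturbations}

For $\tau\in\Rm$, we define
\begin{gather*}
\Cc_\tau=\Big\{\sum_{k\in Q_N}b_kW_k\ :\ |b_k|\le hd^{-2}e^{-\tau(c(|k|)+1/\tau_0)}\Big\},\\
\Phi_z(\tau)=\frac1d\max_{B\in\Cc_\tau}\log|\det(P+B)| .
\end{gather*}
The class $\Cc_1$ corresponds to small changes of the variables $\omega_k$. The much larger class $\Cc_{\tau_0}$ contains the perturbations of Proposition \ref{prop_det}.

\begin{proposition}\label{prop_interp}
There are functions $\Xi_N\ge0$, converging to $\Lc_f$ in $L^1(D)$, such that for almost every $z\in D$ and all $\tau\in[\tau_0,1]$,
\[
\Phi_z(1)\ge\Uc_f(z)-\eta\,\Xi_N(z),\qquad\Phi_z(\tau)-\Phi_z(1)\le(1-\tau)\,\eta\,\Xi_N(z).
\]
\end{proposition}

\begin{proof}
For complex $\tau$, the maximum over $|t_k|\le1$ of
\[
\log\Big|\det\Big(P+hd^{-2}\sum_kt_ke^{-\tau(c(|k|)+1/\tau_0)}W_k\Big)\Big|
\]
is subharmonic and only depends on $\re\tau$. Hence $\Phi_z$ is convex.

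The elements of $\Cc_0$ have norm at most $h$. By \eqref{eq_coh}, Lemma \ref{le_det} and \eqref{eq_int},
\begin{equation}\label{eq_zero}
\Phi_z(0)\le\Uc_f(z)+E_N(z),\qquad E_N\ge0,\qquad\|E_N\|_{L^1(D)}\le Ch\log N .
\end{equation}

We turn to $\tau_0$. For $l,k\in\Zm^{2n}$, subadditivity of $t^s$ and Young's inequality give
\begin{align*}
\tau_0\,c(|l|+|k|)&\le\tau_0(1+8\tau_0)c(|l|)+\rho\big(\sqrt h|k|\big)^s+\Big(\tau_0+\frac18\Big)\frac{\pi h|k|^2}2\\
&\le\tau_0(1+8\tau_0)c(|l|)+\frac{\pi h|k|^2}4+C .
\end{align*}
Reducing a frequency modulo $N$ into $Q_N$ does not increase its length. So by Lemma \ref{le_coh}, item 3, the coefficients $b_m$ of $u_xu_y^*$ in the basis $(W_m)_{m\in Q_N}$ satisfy
\[
|b_m|\,e^{\tau_0c(|m|)}\le C\exp\big(\tau_0(1+8\tau_0)\,c(N\dist(x,y))\big).
\]
Take $\ell(x,y)=\tau_0(1+8\tau_0)c(N\dist(x,y))+C_1\log N$ with $C_1$ large. The perturbation in Proposition \ref{prop_det} then belongs to $\Cc_{\tau_0}$. With an optimal plan and Lemma \ref{le_det}, we get
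\begin{equation}\label{eq_tau}
\Phi_z(\tau_0)\ge\Uc_f(z)-\tau_0(1+8\tau_0)\Tc_z-C_2\av\alpha\log N-C_2h .
\end{equation}
We set
\[
\Xi_N=\max\Big(\Lc_f,\frac{(1+8\tau_0)\Tc_z}\eta\Big)+\frac{C_2\av\alpha\log N+C_2h+E_N}{\tau_0\eta}.
\]
By \eqref{eq_ab} and \eqref{eq_int}, $\int_D\av\alpha dz\le C\eps^2\log N$. So \eqref{eq_par} and Proposition \ref{prop_cost} show that $\Xi_N\to\Lc_f$ in $L^1(D)$. By \eqref{eq_zero} and \eqref{eq_tau},
\[
\Phi_z(\tau_0)\ge\max\big(\Uc_f(z),\Phi_z(0)\big)-\tau_0\eta\,\Xi_N(z).
\]
By convexity, all the slopes of $\Phi_z$ on $[\tau_0,1]$ are at least $-\eta\,\Xi_N(z)$. Both inequalities follow.
\end{proof}

\section{Random symbols}\label{sec_random}

\subsection{Proofs of the theorems}

\begin{proposition}\label{prop_as}
Let $0<s\le1$, $\rho,a>0$ and $f_0\in C^\infty(M)$. The symbol \eqref{eq_random} almost surely satisfies
\[
\int_D(\Uc_f-\eta_N\Lc_f-\Uc_{N,f})_+\,dz=o(\eta_N).
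\]
\end{proposition}

\begin{proof}
Almost surely $|\omega_k|\le C(1+|k|)$, so $f$ is smooth and Section \ref{sec_lower} applies to it. By \eqref{eq_weyl},
\[
T_N(f)=T_N(f_0)+a\sum_k\omega_ke^{-c(|k|)}W_k.
\]
Fix $z$ and the variables $\omega_k$ with $k\notin Q_N$. Then $\det(T_N(f)-z)$ is a non-zero polynomial in the $m=d^2$ remaining variables. We apply Lemma \ref{le_cartan} to it, with
\[
R=\frac{h}{ad^2}\,e^{-1/\tau_0},\qquad\Theta=(2n+10)\log N,\qquad\theta=\tau_0\log(20m).
\]
In its notations, $\mathsf M(\omega,R)=d\,\Phi_z(1)$ and $\mathsf M(\omega,20mR)\le d\,\Phi_z(1-\theta)$. Hence, outside an event of probability $O(N^{-10})$,
\begin{equation}\label{eq_good}
\Uc_{N,f}(z)\ge\Phi_z(1)-\Theta\big(\Phi_z(1-\theta)-\Phi_z(1)\big).
\end{equation}
Let $S_N$ be the set of $z\in D$ where \eqref{eq_good} fails. By Fubini's theorem, Markov's inequality and the Borel--Cantelli lemma, almost surely $S_N$ has area at most $N^{-8}$ for large $N$.

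On $D\setminus S_N$, Proposition \ref{prop_interp} gives $\Uc_{N,f}\ge\Uc_f-(1+\Theta\theta)\eta_N\Xi_N$, and $\Theta\theta\to0$. The functions $\Uc_{N,f}$ and $\Uc_f$ are logarithmic potentials of probability measures supported in $\{|z|\le\|f\|_\infty\}$. They are therefore bounded in $L^2(D)$, and $S_N$ contributes $O(N^{-4})$ to the integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_gevrey}]
Let $f\in G^s_\rho$ and $0<\theta<1$. By \eqref{eq_eta},
\[
(1-\theta^2)\eta_N|k|-\frac{\pi|k|^2}{2N}\le(1-\theta^2)\rho|k|^s.
\]
So Corollary \ref{cor_upper} applies with $(1-\theta)\eta_N$ in place of $\eta_j$. Letting $\theta\to0$ gives item 1. Together with Proposition \ref{prop_as}, it gives the estimate of item 2, simultaneously for all discs.

The measures $\frac1{2\pi}\Delta\Uc_{N,f}$ and $\frac1{2\pi}\Delta\Uc_f$ are the normalised counting measure and the image of $dx$ by $f$. They are supported in $\{|z|\le\|f\|_\infty\}$, as is $\Lc_f$. We may thus assume that $\chi$ has compact support, and \eqref{eq_weyl2} follows.
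\end{proof}

\begin{proof}[Proof of Theorem \ref{th_analytic}]
Item 1 follows from Proposition \ref{prop_as} and from \eqref{eq_zero}, since $\Uc_{N,f}\le\Phi_z(0)$.

For item 2, the bound $|\omega_k|\le C(1+|k|)$ gives, for $0<\theta\le1$,
\[
a_j\sum_k(1+|k|)^3|\omega_k|e^{-\theta^2\rho_j|k|}\le C_\theta\,\rho_j,\qquad\|f_j-f_0\|_\infty\le C\rho_j^4 .
\]
So $f_j\to f_0$ in $C^1$, and $\|f_j\|_{N,(1-\theta^2)\rho_j}$ is bounded uniformly in $N$ and in large $j$. For any choice of $N_j\ge\rho_j^{-2}$, we apply Corollary \ref{cor_upper} with $\eta_j=(1-\theta)\rho_j$, and let $\theta\to0$. This shows that
\[
\limsup_{N\to\infty}\int_D(\Uc_{N,f_j}-\Uc_{f_j}+\rho_j\Lc_{f_0})_+\,dz=o(\rho_j).
\]
The negative part is controlled by Proposition \ref{prop_as} and by the convergence $\Lc_{f_j}\to\Lc_{f_0}$ of Lemma \ref{le_L}. Finally, $\|\Uc_{f_j}-\Uc_{f_0}\|_{L^1(D)}=O(\rho_j^4)$ by \eqref{eq_int}.
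\end{proof}

\begin{proof}[Proof of Theorem \ref{th_smooth}]
Let $b>0$ and $\eta=b(h\log N)^{1/2}$. The quantity $2\eta|k|-\pi h|k|^2/2$ is at most $1$ for $|k|\le N^{1/3}$. For larger $k$, it is at most $b^2\log N\le3b^2\log|k|$. Since $f$ is smooth, $\|f\|_{N,2\eta}$ is bounded. Corollary \ref{cor_upper} gives
\[
\|\Uc_{N,f}-\Uc_f\|_{L^1(D)}\ge\eta\Big(\int_D\Lc_f\,dz-o(1)\Big).
\]
The integral is positive by Lemma \ref{le_L}, and $b$ is arbitrary.
\end{proof}

\subsection{Description of the spectrum}

Taking $\chi(z)=|z|^2$ in \eqref{eq_weyl2}, we find that almost surely
\[
\frac1{N^n}\sum_j|\lambda_j|^2=\int_M|f|^2dx-\frac{2\eta_N}\pi\int_\Cm\Lc_f\,dz+o(\eta_N).
\]
The spectrum is thus contracted with respect to the Weyl measure, by an amount proportional to the total transport length.

The almost sure statement cannot hold for all symbols. A trigonometric polynomial belongs to $G^s_\rho$ for every $\rho$. If its bracket is not zero, item 1 of Theorem \ref{th_gevrey} shows that its remainder is much larger than $\eta_N$.

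\begin{example}
Let $n=1$ and $f_0(x)=\cos2\pi x'+i\cos2\pi x''$, the symbol of the Scottish flag matrix \cite{TE,BO}. A point $z$ of the open square $\max(|\re z|,|\im z|)<1$ has four preimages. They are the vertices of a rectangle and have alternating orientations. The two possible matchings are horizontal and vertical, and
\[
\Lc_{f_0}(z)=\frac2\pi\min\big(\arccos|\re z|,\arccos|\im z|\big).
\]
The optimal matching changes across the two diagonals. Consequently $-\frac1{2\pi}\Delta\Lc_{f_0}$ contains a positive measure carried by them. Its density with respect to arc length is $\sqrt2\,\pi^{-2}(1-t^2)^{-1/2}$ at the points $\pm t\pm it$. These diagonals are the curves on which the eigenvalues of the unperturbed matrix are found. By Theorem \ref{th_analytic}, they are already visible in the first correction to the Weyl law.
\end{example}

Two questions are left open. In the analytic class, we determine the eigenvalue distribution only to first order in $\rho$, and we do not prove that $\Uc_{N,f}$ converges for fixed $\rho$. We also expect \eqref{eq_weyl2} to hold on any compact real-analytic Kähler manifold, with the geodesic distance as cost. Our proof uses the translations of the torus and does not give this.

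\appendix

\section{Two inequalities on polynomials}\label{sec_app}

Let $\mathsf H(\theta)=-\theta\log\theta-(1-\theta)\log(1-\theta)$. For a product of a polynomial in $\xi$ and a polynomial in $\zeta$, the next lemma is due to Anari and Oveis Gharan \cite{AOG}, and our proof follows theirs.

\begin{lemma}\label{le_cap}
Let $F=\sum_{S,T\subset\{1,\dots,I\}}F_{S,T}\,\xi^S\zeta^T$ have non-negative coefficients. Assume that $F$ is identically zero, or does not vanish when $\im\xi_j>0>\im\zeta_j$ for all $j$. Then, for $\theta\in[0,1]^I$,
\[
\sum_SF_{S,S}\ge e^{-\sum\mathsf H(\theta_j)}\inf_{\xi,\zeta>0}\frac{F(\xi,\zeta)}{\prod_j(\xi_j\zeta_j)^{\theta_j}} .
\]
\end{lemma}

\begin{proof}
A polynomial is called stable if it has no zero when all its variables lie in the open upper half-plane. A partial derivative of a stable polynomial is stable or zero, and so is its specialisation at a real value of one variable \cite[Lemma 2.4]{Wag}.

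We argue by induction on $I$, the case $I=0$ being trivial. Assume $F\neq0$, and write $F=A_0+A_1\xi_I+A_2\zeta_I+A_3\xi_I\zeta_I$. For $\sigma>0$, we substitute $\xi_I=t$ and $\zeta_I=\sigma/t$, and multiply by $t$. The polynomial
\[
A_1t^2+(A_0+\sigma A_3)t+\sigma A_2
\]
is stable in the variables $t$ and $(\xi_j,-\zeta_j)_{j<I}$. Differentiating at $t=0$ with $\sigma=1$, we see that $A_0+A_3$ satisfies the hypotheses of the lemma. Its diagonal coefficients have the same sum as those of $F$.

Now give positive values to the variables of index $j<I$. The polynomial in $t$ is zero or has only real roots, so $(A_0+\sigma A_3)^2\ge4\sigma A_1A_2$ for all $\sigma>0$. This implies $A_1A_2\le A_0A_3$. Hence
\[
\inf_{\xi_I\zeta_I=\sigma}F=A_0+\sigma A_3+2\sqrt{\sigma A_1A_2}\le\big(\sqrt{A_0}+\sqrt{\sigma A_3}\big)^2 .
\]
For $a,b\ge0$, we have $\inf_{t>0}(a+bt)t^{-\theta}=e^{\mathsf H(\theta)}a^{1-\theta}b^\theta\le a+b$. Using this twice,
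\[
\inf_{\xi_I,\zeta_I>0}\frac F{(\xi_I\zeta_I)^{\theta_I}}\le e^{2\mathsf H(\theta_I)}A_0^{1-\theta_I}A_3^{\theta_I}\le e^{\mathsf H(\theta_I)}(A_0+A_3).
\]
We conclude by applying the induction hypothesis to $A_0+A_3$.
\end{proof}

The second lemma combines Cartan's estimate with the classical reduction to rays used for Remez inequalities \cite{BG}.

\begin{lemma}\label{le_cartan}
Let $F$ be a non-zero polynomial on $\Cm^m$, $m\ge2$, and let
\[
\mathsf M(w,R)=\max\big\{\log|F(w')|:\ |w'_j-w_j|\le R\text{ for all }j\big\}.
\]
Let $0<R\le m^{-3}$ and $\Theta\ge3$, and let $\omega$ be a standard complex Gaussian vector. With probability at least $1-Cme^{-\Theta}-me^{-m^2}$, where $C$ is absolute,
\[
\log|F(\omega)|\ge\mathsf M(\omega,R)-\Theta\big(\mathsf M(\omega,20mR)-\mathsf M(\omega,R)\big).
\]
\end{lemma}

\begin{proof}
We tile $\Rm^{2m}$ by cubes $K$ of side $mR$. Let $K'$ be the concentric cube of side $(m+2)R$, whose volume is at most $e^4$ times that of $K$. Let $w_*$ be a point where $|F|$ is maximal on $K'$, and let $M_1=\log|F(w_*)|$. Let $M_2$ be the maximum of $\log|F(w_*+t(w-w_*))|$ for $w\in K'$ and complex $|t|\le2e$. For every $\omega\in K$,
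\[
\mathsf M(\omega,R)\le M_1\le M_2\le\mathsf M(\omega,20mR).
\]
We use Cartan's minimum modulus theorem \cite[Chapter I, Theorem 11]{Lev}. If $\phi$ is holomorphic on $|t|\le2e$ with $\phi(0)=1$, then $\log|\phi|\ge-\Theta\log\max|\phi|$ on the unit disc, outside discs whose radii have sum at most $Ce^{-\Theta}$. So on each segment from $w_*$ to $\partial K'$, the inequality
\[
\log|F|\ge M_1-\Theta(M_2-M_1)
\]
fails on a proportion at most $Ce^{-\Theta}$. In polar coordinates centred at $w_*$, the normalised volume of $K'$ has radial density $2mt^{2m-1}\le2m$. Hence the inequality fails on a proportion at most $Cme^{-\Theta}$ of $K$.

Since $R\le m^{-3}$, the Gaussian density varies by a bounded factor on each cube meeting $\{\max|w_j|\le m\}$. The complement of this set has probability at most $me^{-m^2}$.
\end{proof}

\end{document}
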